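\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tc}{\mathtt c}
\newcommand{\tb}{\mathtt b}
\newcommand{\sW}{\mathsf W}
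\newcommand{\DC}{\mathtt{DC}}
\newcommand{\LD}{{\rm(LD)}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Dom}{\om\cdot\pa_\ph}

\begin{document}

\title{{\bf Persistence of spatially quasi-periodic\\ finite gap solutions of KdV}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We show that most finite gap solutions of KdV on the real line, of any genus and of any size, survive small
quasi-linear Hamiltonian perturbations which are analytic, reversible and translation invariant.
The solutions obtained are quasi-periodic in space as well as in time.
Earlier persistence theorems for large finite gap solutions require periodicity in space,
which for two or more gaps selects a set of measure zero.

\tableofcontents

\section{Introduction}

The Korteweg-de Vries (KdV) equation on the real line,
\be\label{kdv}
\pa_t u=-\pa_x^3u+6u\pa_xu\,,\qquad x\in\R\,,
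\ee
has a distinguished family of bounded solutions which do not decay: the {\em finite gap solutions},
or multi-phase waves (\cite{DMN}, \cite{IM}). Those with $g$ gaps have the form
\be\label{fg}
u(t,x)=q(\ka x+\om t+\ph_0)\,,\qquad \ka,\om\in\R^g\,,\quad \ph_0\in\T^g:=(\R/2\pi\Z)^g\,,
\ee
where $q$ is a real analytic function on $\T^g$. Once the average of $q$ is fixed, they depend on $2g$ parameters besides $\ph_0$,
and the wave numbers $\ka$ and frequencies $\om$ can locally be taken as these parameters.

It is a basic question whether such waves exist only because KdV is integrable, or whether they survive perturbations of the equation.
KAM theory answers it for the waves which are periodic in $x$. But \eqref{fg} is periodic in $x$ only if
the components of $\ka$ are commensurable, and for $g\ge2$ this is a condition of measure zero.
A typical finite gap solution is quasi-periodic in space, and to our knowledge its persistence has remained open,
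even for semilinear perturbations. The purpose of this paper is to prove it, see Theorem \ref{main} below.

We consider the equations
\be\label{pde}
\pa_tu=\pa_x\nabla H_\e(u)\,,\qquad H_\e(u):=\int \tfrac12u_x^2+u^3+\e f(u,u_x)\,dx\,,
\ee
where the density $f$ is real analytic on $\R^2$ and satisfies the reversibility condition
\be\label{rev}
f(u,-u_x)=f(u,u_x)\,.
\ee
The integral is formal, and \eqref{pde} stands for
$$
\pa_tu=\pa_x\big(-u_{xx}+3u^2+\e f_u(u,u_x)-\e\,\pa_x f_{u_x}(u,u_x)\big)\,.
$$
The perturbation is {\em quasi-linear}, since it contains the term $-\e f_{u_xu_x}\pa_x^3u$.
\\[1mm]
{\em Finite gap tori.}
A torus of $g$-gap solutions is determined by the edges $E_0<\dots<E_{2g}$ of the spectrum of $-\pa_x^2+u$.
By a theorem of Bikbaev and Kuksin \cite{BK}, the vector
$$
p:=(\ka,\om)\in\R^{2g}
$$
is a real analytic local coordinate at every point of the manifold of tori with zero average.
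Throughout, $g\ge1$ is arbitrary and $\Xi\subset\R^{2g}$ is a compact subset of such a coordinate chart.
For $p\in\Xi$ we write $q=q(\ph;p)$ for the corresponding function in \eqref{fg}, normalized to be even in $\ph$
(see Section \ref{sec:floquet}). No smallness is assumed on $q$. For $\gamma>0$ let
$$
\DC(\gamma):=\big\{(\ka,\om)\,:\ |\ka\cdot\ell|\ge\gamma|\ell|^{-g}\quad\forall\,\ell\in\Z^g\setminus\{0\}\big\}\,.
$$

\begin{theorem}\label{main}
Let $f$ be real analytic and satisfy \eqref{rev}. There is $\rho>0$ such that for every $\delta>0$ there exist
$\e_0,\gamma,C>0$ with the following property. For every $|\e|\le\e_0$ there is a measurable set
$\Xi_\e\subset\Xi\cap\DC(\gamma)$ with
$$
|\Xi\setminus\Xi_\e|\le\delta\,,
$$
and for every $p=(\ka,\om)\in\Xi_\e$ there is an even, real analytic function $U_\e:\T^g\to\R$ with
$$
\sup_{|{\rm Im}\,\ph_j|\le\rho/2}|U_\e(\ph)-q(\ph;p)|\le C|\e|\,,
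$$
such that $u(t,x)=U_\e(\ka x+\om t+\ph_0)$ solves \eqref{pde} on $\R\times\R$ for every $\ph_0\in\T^g$.
\end{theorem}

Thus the set of tori which persist has asymptotically full measure as $\e\to0$, and each perturbed solution stays
$O(\e)$-close to the finite gap solution \eqref{fg} for all $t$ and all $x$. We add some remarks.
\begin{description}
\item (R1) The functions $\pa_{\ph_j}q$ are linearly independent, hence so are the $\pa_{\ph_j}U_\e$ for small $\e$.
Therefore $u(t,\cdot)$ has $g$ rationally independent wave numbers. Tori with nonzero average are covered by a Galilean transformation.
\item (R2) The proof only uses a bound for $f$ on a fixed complex domain, so $f$ may depend on $\e$.
This gives multi-phase waves for equations without a small parameter. If $G$ is analytic and $G''(c)\neq0$, the substitution
$u=c+6\lambda^2G''(c)^{-1}v(\lambda(x+G'(c)t),\lambda^3t)$ turns
$\pa_tu=-\pa_x^3u+\pa_xG(u)$ into \eqref{pde} for $v$, with $\e=\lambda^2$.
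\item (R3) We do not treat densities which depend on $x$ or violate \eqref{rev}, and we make no claim on the stability of the solutions.
\end{description}

\noindent
We now compare Theorem \ref{main} with earlier work.
\begin{enumerate}
\item On a circle, the persistence of finite gap solutions of arbitrary size is due to Kuksin \cite{K98}, \cite{K}
and Kappeler-P\"oschel \cite{KP} for semilinear perturbations, and to Berti-Kappeler-Montalto \cite{BKM} for quasi-linear ones.
In these theorems $\ka$ is frozen and the admissible size of $\e$ depends on the period, so irrational $\ka$ cannot be reached by approximation.
Their proofs diagonalize the linearized equation, using the second Melnikov conditions.
On the line the normal frequencies fill intervals, and these conditions cannot hold.
\item For non-integrable dispersive equations, the closest results on solutions which are quasi-periodic in space concern small amplitudes.
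Wang \cite{W1}, \cite{W2} constructed such solutions for NLS by bifurcation from linear waves.
Recently Liu-You-Yuan \cite{LYY} proved the persistence of small one and two gap solutions of KP equations.
For the integrable equation \eqref{kdv} with quasi-periodic data we refer to \cite{DG}, \cite{BDGL}.
\item The number of phases matters. For $g\le2$ the points $(\ka\cdot\ell,\om\cdot\ell)$, $\ell\in\Z^g$, typically form a discrete subset of the plane.
For $g\ge3$ they are typically dense, so they come arbitrarily close to every resonance of the linearized equation.
\end{enumerate}

\noindent
{\em Ideas of the proof.}
We follow the strategy introduced in \cite{BKM} and \cite{KM} to reconcile large amplitudes with quasi-linear perturbations.
Integrability is used to diagonalize the linearized KdV equation, by a transformation which has a pseudo-differential expansion.
The perturbation, which dominates at high frequency, is absorbed by reducing the highest order coefficient to a constant.
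On the line we have no Birkhoff coordinates at our disposal. What remains of them is their differential, namely the
Floquet solutions of the linearized equation, used in the periodic case by Krichever \cite{Kr} and Kuksin \cite{K}.
Their expansion at infinity yields a resolution of the identity on $\T^g$ with uniform exponential decay (Section \ref{sec:int}).
The reduction of the highest order (Section \ref{sec:red}) uses the change of variable of \cite{BBM}, \cite{BKM}.
We make it an unknown of the Newton scheme and linearize with the good unknown of Alinhac \cite{Al}.

The reducibility scheme of \cite{BKM} has to be replaced. We embed the linearized operator in a family $\cL(\theta)$
indexed by a Bloch parameter $\theta\in\R^2$, and prove large deviation estimates in $\theta$ by a multiscale analysis
in the style of Craig-Wayne \cite{CW} and Bourgain \cite{B05}. From Bourgain-Goldstein-Schlag \cite{BGS} we take the use of Cartan's estimate.
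From Bourgain \cite{B07} (see also \cite{JLS}) we take the idea of finding an annulus free of resonances, by eliminating $\theta$ between
resonances at widely separated distances. Two features of our problem require further arguments.
\begin{itemize}
\item The operator is not close to a diagonal one. We therefore work with approximate columns of the inverse instead of
Green's functions of finite boxes. The Floquet solutions provide these columns at the first scales.
\item The resonant set is unbounded, and semi-algebraic elimination fails far from the origin.
There we use the high frequency structure of the reduced operator, which confines the resonances to a single curve with known slope.
\end{itemize}

\noindent
{\em Notation.}
We set $\pa:=\ka\cdot\pa_\ph$ and $e_n:=e^{\ii n\cdot\ph}$, and identify a function on $\T^g$ with the sequence of its Fourier coefficients.
For $\ell\in\Z^g$, $|\ell|:=\sum|\ell_j|$ and $\langle\ell\rangle:=1+|\ell|$. On $\C^2$ and $\C^{2g}$ we use the maximum norm.
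For $\theta=(\xi,\eta)$ we write
$$
p\cdot\ell:=(\ka\cdot\ell,\om\cdot\ell)\,,\qquad (\xi_\ell,\eta_\ell):=\theta+p\cdot\ell\,.
$$
By $\bS\subset\Z^g$ we denote the set of $\ell$ with $|\ell|\le1$.
The number $\rho>0$ is fixed so small that $q$ and the functions $\chi$ of Proposition \ref{prop:fg} are holomorphic and bounded
for $|{\rm Im}\,\ph_j|\le6\rho$, and $f$ is holomorphic near the range of $(q,\pa q)$ on this strip, for all $p$ in a complex neighbourhood of $\Xi$.
Unless otherwise stated, constants $C,c>0$ depend only on $\Xi,f,\gamma$.

A {\em scale} is a power of $2$. All statements on a scale $M$ are made for $M$ larger than such a constant.
We let $A$ be a large integer, depending only on $g$ and fixed in Section \ref{sec:ms}, and put
\be\label{consts}
\begin{gathered}
\sigma:=\frac{A^{-10}}{30g}\,,\qquad \tb:=\frac2\sigma\,,\qquad
\rho_M:=\rho\Big(1+\frac1{\log_2M}\Big)\,,\qquad r_M:=2^{-(\log_2M)^{\tb+2}}\,,\\
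Y_i=Y_i(M):=M^{A^{i-10}}\,,\quad 0\le i\le10\,.
\end{gathered}
\ee
Thus $Y_{i+1}=Y_i^A$, $Y_{10}=M$ and $\rho_{M/2}-\rho_M\ge\rho(\log_2M)^{-2}$.
By $m(M)$ we denote the scale in $[(\log_2M)^\tb,2(\log_2M)^\tb)$.
An {\em $M$-cube} is a half-open dyadic cube $Q\subset\R^{2g}$ of side $r_M$,
and $\widehat Q\subset\C^{2g}$ is the polydisc of radius $r_M$ with the same centre.
If $Q$ meets $\DC(\gamma)$, then on $\widehat Q$
\be\label{dio}
|\ka\cdot\ell|\ge\tfrac\gamma2|\ell|^{-g}\,,\qquad 0<|\ell|\le M\,.
\ee

\section{Preliminaries}

\subsection{Function spaces and linear operators}

We use the following norms for functions on $\T^g$ and for matrices indexed by subsets of $\Z^g$:
$$
\|w\|_r:=\sum_\ell|w_\ell|e^{r|\ell|}\,,\qquad \|T\|_r:=\sup_n\sum_\ell|T_{\ell n}|e^{r|\ell-n|}\,.
$$
Both are submultiplicative, and $\|Tw\|_r\le\|T\|_r\|w\|_r$.
Let $\Pi_L$ be the projection on the modes $|\ell|\le L$ and $\Pi_L^\perp:={\rm Id}-\Pi_L$. Then
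$\|\Pi_L^\perp w\|_{r'}\le e^{-(r-r')L}\|w\|_r$ for $r'\le r$.

A {\em coefficient} is a pair $\tc=(m_3,a_1)$, where $m_3\in\C$ and $a_1$ is an even function on $\T^g$. Its norm is
$\|\tc\|_r:=|m_3|+\sum\langle\ell\rangle|(a_1)_\ell|e^{r|\ell|}$. We associate with it the operators
$\cL(\theta)=\cL(\theta;p,\tc)$,
\be\label{defL}
(\cL(\theta)w)_\ell:=(\eta_\ell-m_3\xi_\ell^3)w_\ell-\xi_\ell\,(a_1w)_\ell\,.
\ee
They satisfy
\be\label{cov}
\ii\cL(0)=\Dom+m_3\pa^3-\pa\circ a_1\,,\qquad \cL(\theta)(e_nw)=e_n\cL(\theta+p\cdot n)w\,,
\ee
and $\cL(0)$ exchanges even and odd functions. The linearized KdV equation at $q$ corresponds to
$$
\tc^0(p):=(1,6q(\cdot\,;p))\,,\qquad \cL^0(\theta):=\cL(\theta;p,\tc^0(p))\,.
$$
Let $C_0-1$ be a bound for $\|\tc^0(p)\|_{2\rho}$ on a complex neighbourhood of $\Xi$.
We call $\tc$ {\em $M$-admissible} if $|m_3-1|\le1/10$ and $\|\tc\|_{\rho_{M/2}}\le C_0$.
If $\|\tc\|_r,\|\tc'\|_r\le2C_0$ and $w=\Pi_Lw$, then \eqref{defL} gives
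\be\label{pert}
\big\|\big(\cL(\theta;p,\tc)-\cL(\theta';p',\tc')\big)w\big\|_r\le
C(1+L+|\xi|+|\xi'|)^3\big(|\theta-\theta'|+|p-p'|+\|\tc-\tc'\|_r\big)\|w\|_r\,.
\ee

\begin{definition}\label{def:reg}
Let $(p,\tc)$ be real. A point $\theta\in\R^2$ is {\sc $M$-regular} if there is $w=\Pi_Mw$ with
$$
\|w\|_{\rho_M}\le e^{\sqrt M}\,,\qquad \|\cL(\theta)w-e_0\|_{\rho_M}\le1/4\,.
$$
Otherwise it is {\sc $M$-singular}. We say that $(p,\tc)$ satisfies the {\sc large deviation estimate} $\LD_M$ if
$$
\big|\{\xi\in\R:\ (\xi,\eta)\text{ is $M$-singular}\}\big|\le e^{-M^\sigma}\qquad\forall\,\eta\in\R\,.
$$
\end{definition}

Since $\cL(\theta)$ has real matrix elements, $w$ can be taken with real Fourier coefficients.
Trying $w=e_0/(\eta-m_3\xi^3)$ we see that, for $M$-admissible $\tc$, every $M$-singular point satisfies
\be\label{near}
|\eta-m_3\xi^3|\le C(1+|\xi|)\,,\qquad\text{hence}\qquad |\xi|\le C(1+|\eta|)^{1/3}\,.
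\ee

\begin{lemma}{\bf (Gluing)}\label{lem:glue}
Given trigonometric polynomials $w^{(n)}$, $|n|\le L$, let $W$ and $R$ be the matrices with columns
$e_nw^{(n)}$ and $e_n(\cL(\theta+p\cdot n)w^{(n)}-e_0)$. If $T:=\Pi_L({\rm Id}+R)$ is invertible on the range of $\Pi_L$,
then $w:=WT^{-1}e_0$ satisfies, for $r'\le r$,
$$
\|w\|_r\le\|W\|_r\|T^{-1}\|_r\,,\qquad \|\cL(\theta)w-e_0\|_{r'}\le e^{-(r-r')L}\|R\|_r\|T^{-1}\|_r\,.
$$
\end{lemma}

\begin{proof}
By \eqref{cov}, $\cL(\theta)W={\rm Id}+R$. Hence $\cL(\theta)w-e_0=\Pi_L^\perp RT^{-1}e_0$.
\end{proof}

\begin{lemma}{\bf (High frequencies)}\label{lem:high}
Let $(\log_2M)^8\le m\le M$. For $M$-admissible $\tc$, for $p$ near $\Xi$ satisfying \eqref{dio} for $0<|\ell|\le m$,
and for real $|\eta|\ge m^{13g}$, there is a number $\zeta(\eta)=\zeta(\eta;p,\tc)$, holomorphic in $(p,\tc)$ and real for real $(p,\tc)$, such that
\be\label{zeta}
|\zeta|\le C|\eta|^{1/3}\,,\qquad c|\eta|^{-2/3}\le|\pa_\eta\zeta|\le C|\eta|^{-2/3}\,.
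\ee
If $(p,\tc)$ is real, every $M$-singular point $(\xi,\eta)$ with $|\eta|\ge m^{13g}$ satisfies $|\xi-\zeta(\eta)|\le e^{-\sqrt m}$.
\end{lemma}

\begin{proof}
We let $\eta$ vary in a complex disc of radius $|\eta|/10$ around its real value.
Let $\xi^0:=(\eta/m_3)^{1/3}$ be the branch which is real for real arguments, and $X:=|\xi^0|\ge m^{4g}$.
Put $\mathsf d(\theta):=\eta-m_3\xi^3$ and $r:=\rho_{M/2}$. On the disc $\Delta:=\{|\xi-\xi^0|\le X^{-1/2}\}$ one has
$2X^2|\xi-\xi^0|\le|\mathsf d(\theta)|\le4X^2|\xi-\xi^0|$. For $0<|\ell|\le m$, by \eqref{dio},
$$
|\mathsf d(\theta+p\cdot\ell)-\mathsf d(\theta)|\ge\gamma m^{-g}X^2-Cm\ge5X^{3/2}\,,
$$
so that $|\mathsf d(\theta+p\cdot\ell)|\ge X^{3/2}$. On functions supported in $|\ell|\le m$ the second term in \eqref{defL} has norm at most $CX$.
By a Neumann series there is a unique $v=\Pi_mv$ with $v_0=1$ and $\Pi_m\cL(\theta)v=s\,e_0$ for some $s\in\C$.
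Both $v$ and $s$ are holomorphic in all the variables, and
$$
\|v\|_r\le2\,,\qquad |s-\mathsf d(\theta)|\le CX\,,\qquad \|\Pi_m^\perp\cL(\theta)v\|_r\le CX\,.
$$
By Rouch\'e's theorem $s$ has exactly one zero $\zeta$ in $\Delta$, and $|\zeta-\xi^0|\le C/X$.
Cauchy's estimate in $\eta$ gives \eqref{zeta}. The minimum principle, applied to $s/(\xi-\zeta)$, gives $|s|\ge\frac12X^2|\xi-\zeta|$ on $\Delta$.

Now let all the variables be real. If $\xi\in\Delta$ and $|\xi-\zeta|\ge e^{-\sqrt m}$, then $w:=v/s$ satisfies
$\|w\|_r\le e^{\sqrt m}$ and
$$
\|\cL(\theta)w-e_0\|_{\rho_M}\le C\exp\big(\sqrt m-\rho m(\log_2M)^{-2}\big)\le1/4\,.
$$
If $\xi\notin\Delta$, then $|\mathsf d(\theta)|\ge\frac12X^{-1/2}\max(X,|\xi|)^2$, and $\theta$ is regular by \eqref{near}.
\end{proof}

\subsection{Semi-algebraic sets and Cartan's estimate}

A subset of $\R^d$ has {\em complexity} $D\ge2$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$.
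The complexity of a map is that of its graph. We use the following standard facts, see \cite{BPR}, and \cite{Wo} for the last one.
The dimensions are bounded in terms of $g$, and so is every exponent $C$ in a bound of the form $D^C$.
\begin{description}
\item (SA1) A set defined from sets of complexity $D$ by a first order formula of bounded length has complexity $D^C$,
and it has at most $D^C$ connected components.
\item (SA2) Let $S\subset\R^d\times\R^{d'}$ have complexity $D$. There is a map of complexity $D^C$ which selects a point in each nonempty fibre of $S$.
If $d'=1$, the boundary points of the fibres lie on the graphs of at most $D^C$ functions of complexity $D^C$ (cylindrical decomposition).
A map of complexity $D$ is $C^1$ off a null set. A function of one variable of complexity $D$ is monotone and $C^1$ on each of at most $D^C$ intervals,
which cover its domain up to $D^C$ points.
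\item (SA3) In a square of side $X\ge1$, the $t$-neighbourhood, $t\le1$, of the boundary of a planar set of complexity $D$ has area at most $D^CX^2t$.
\end{description}

The next lemma is a variant of the lemma on steep planes \cite[Lemma 9.9]{B05}. We give a direct proof.

\begin{lemma}{\bf (Steep planes)}\label{lem:steep}
Let $Q\subset\R^{2g}$ be a cube of side at most $1$. Let $Z\subset Q\times[-X,X]^2$, $X\ge1$, have complexity $D$,
and assume that each fibre $Z(p)\subset\R^2$ has area at most $\delta\le1$. Then, for $1\le L<M$,
$$
\big|\{p\in Q:\ p\cdot\ell\in Z(p)\ \text{ for some }\ L<|\ell|\le M\}\big|\le D^C\big(X/L+M^g\delta^{1/3}\big)\,.
$$
\end{lemma}

\begin{proof}
It suffices to treat, for a fixed $j$, the vectors $\ell$ with $|\ell_j|\ge|\ell|/g$.
By Fubini's theorem we may freeze all the parameters except $s:=(\ka_j,\om_j)$. Then $Z\subset\R^4$ has volume at most $\delta$,
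and $p\cdot\ell=\ell_js+{\rm const}$. Let $t:=\delta^{1/3}$ and $S_\ell:=\{s:p\cdot\ell\in Z(s)\}$.
By (SA3), the points which lie within $t$ of the boundary of some $S_\ell$ cover an area at most $D^CM^gt$.
The other points of $\bigcup S_\ell$ belong to
$$
S:=\big\{s:\ \exists\,z\in\R^2,\ k\in\R\,,\ |k|\ge L/g\,,\ \text{ such that }\ (s+h,z+kh)\in Z\ \ \forall\,|h|\le t\big\}\,.
$$
This set does not involve $\ell$ and has complexity $D^C$. Select $z(s),k(s)$ on $S$ by (SA2).
The components of $z$ are bounded by $X$ and piecewise monotone on coordinate lines, so $\int_S\|dz\|\le D^CX$.
Hence, outside a subset of area $D^CX/L$, the points of $S$ lie in an open set $S'\subset S$ on which $z,k$ are $C^1$ and $\|dz\|<L/(2g)$.

The map $(s,h)\mapsto(s+h,z(s)+k(s)h)$ sends $S'\times\{|h|\le t\}$ into $Z$. Its Jacobian is
$\det(k\,{\rm Id}-dz-h\otimes dk)$. This is an affine function of $h$, and at $h=0$ it is at least $(2g)^{-2}$.
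By (SA1) every point has at most $D^C$ preimages at which the Jacobian is not zero.
The area formula gives $|S'|\,t^2\le D^C\delta$, that is, $|S'|\le D^C\delta^{1/3}$.
\end{proof}

We shall also use Cartan's estimate (\cite[Lecture 11]{Le}) in the following form.

\begin{lemma}\label{lem:cartan}
Let $\mathsf f$ be holomorphic with $|\mathsf f|\le e^H$ on the disc $|\xi-\xi'|\le\varrho$, where $\xi'\in\R$ and $H\ge1$.
Let $I:=[\xi'-\varrho/10,\xi'+\varrho/10]$ and assume $|\mathsf f(\xi'')|\ge e^{-H}$ for some $\xi''\in I$. Then, with absolute constants,
$$
\big|\{\xi\in I:\ |\mathsf f(\xi)|<e^{-Ht}\}\big|\le C\varrho\,e^{-ct}\qquad\forall\,t\ge1\,.
$$
\end{lemma}

\section{Integrable features of KdV}\label{sec:int}

\subsection{Floquet solutions}\label{sec:floquet}

We recall some classical facts, see \cite{IM}, \cite[Chapter 3]{BBEIM}, \cite[Chapter 1]{GH}.
Given $E_0<\dots<E_{2g}$, let $\Gamma$ be the Riemann surface
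$$
y^2=\mathsf R(E):=\prod_{i=0}^{2g}(E-E_i)\,,
$$
and let $P\mapsto P^*$ be the exchange of its sheets. The {\em gaps} are the intervals $(E_{2j-1},E_{2j})$, $1\le j\le g$. Let
$$
\xi(P):=\int_{E_0}^P\frac{N_1(E)}{y}\,dE\,,\qquad \Omega(P):=\int_{E_0}^P\frac{N_3(E)}{y}\,dE\,.
$$
The real polynomials $N_1=E^g+\dots$ and $N_3=12E^{g+1}+\dots$ are determined by requiring that both differentials have integral zero over each gap,
and that $\Omega=8E^{3/2}+O(E^{-1/2})$ at infinity. In particular $N_1$ and $N_3$ have a zero in each gap, and $\xi=2E^{1/2}+O(E^{-1/2})$.
The wave numbers and the frequencies are $\ka_j=\xi(E_{2j})$ and $\om_j=\Omega(E_{2j})$, and $0<\ka_1<\dots<\ka_g$.

Cut $\Gamma$ along the $g$ cycles which lie over the gaps. Then $\xi$ maps the cut surface conformally onto the plane with the slits
$\pm\ka_j+\ii[-h_j,h_j]$, where $h_j>0$, and $\xi(P^*)=-\xi(P)$. The finite branch points correspond to the points of $\ka\cdot\bS=\{0,\pm\ka_j\}$.
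As in \cite{MO}, by the Riemann mapping theorem and Carath\'eodory's kernel theorem, $(E_0,\ka,h)$ are global continuous coordinates
on the set of all $(E_0,\dots,E_{2g})$, and the gaps shrink to the points $E_0+\ka_j^2/4$ as $h\to0$.
We regard functions on the cut surface as functions of $\xi$. On a slit we take the limit from the right.

Let $\Theta$ be the Riemann theta function of $\Gamma$, normalized to be $2\pi$-periodic. It is even and positive on $\T^g$.
Let $\mathsf A$ be the corresponding Abel map based at $\infty$, so that $\mathsf A(P^*)=-\mathsf A(P)$.

\begin{proposition}\label{prop:fg}
{\bf (Its-Matveev formulas)} The function $q={\rm const}-2\pa^2\log\Theta$ yields the solutions \eqref{fg}. Set
$$
\chi(\ph;P):=\frac{\Theta(\ph+\mathsf A(P))}{\Theta(\ph)}\,,\qquad
\psi_P(t,x):=e^{\frac\ii2(\xi(P)x+\Omega(P)t)}\chi(\ka x+\om t+\ph_0;P)\,.
$$
(i) The quotient $\psi_P(t,x)/\psi_P(0,0)$ is single valued on $\Gamma$, and $\pa_x\psi_P^2$ solves the KdV equation linearized at \eqref{fg}.\\
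(ii) For finite $P$ one has $\chi(\ph;P)\chi(\ph;P^*)=\lambda(P)F(\ph;E)$, where $\lambda$ is holomorphic and has no zeros,
and $F$ is a monic polynomial of degree $g$ in $E$. For every $E$, the function $\pa F(\cdot\,;E)$ is a linear combination of the $\pa_{\ph_j}q$.
\end{proposition}

The last assertion expresses that the flows of the KdV hierarchy are linear on the torus. We put
$$
\phi(\ph;\xi):=\chi(\ph;P)^2/\lambda(P)=\sum_n\phi_n(\xi)e_n\,.
$$
Since $\chi(\ph;P^*)=\chi(-\ph;P)$, the function $F$ is even in $\ph$ and $\phi(\ph;\xi)\phi(-\ph;\xi)=F(\ph;E)^2$.
The function $\phi$ is holomorphic in $\xi$ up to the slits. As $\mathsf A$ is holomorphic at $\infty$, for large $\xi$ there is a convergent expansion
\be\label{expansion}
\phi(\ph;\xi)=E^g\Big(1+\sum_{k\ge1}\phi^{(k)}(\ph)\,\xi^{-k}\Big)\,,\qquad |{\rm Im}\,\ph_j|\le6\rho\,.
\ee
It is the counterpart of the pseudo-differential expansion in \cite{KM}, \cite{BKM}. For $k\in\Z^g$ we define
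$$
\sW_k(\xi):=\frac{\phi_{-k}(\xi)}{2\,yN_1}\,(\xi-\ii\pa)\phi(\cdot\,;\xi)\,.
$$
Fix $h_0>0$ smaller than all the $h_j$, for all $p\in\Xi$. In the strip $|{\rm Im}\,\xi|\le h_0$ the function $N_1$ has no zeros,
and $y$ has only simple zeros, at $\ka\cdot\bS$. By \eqref{expansion} and Proposition \ref{prop:fg}-(i), in this strip
\be\label{Wk}
\|\sW_k(\xi)\|_{4\rho}\le Ce^{-4\rho|k|}\Big(1+\frac1{\dist(\xi,\ka\cdot\bS)}\Big)\,,\qquad
\cL^0(\xi,\eta)\sW_k(\xi)=(\eta-\Omega(\xi))\sW_k(\xi)\,.
\ee

The completeness of squared eigenfunctions is a classical theme (see e.g. \cite{Kr}). We need it in the following form.

\begin{lemma}{\bf (Resolution of the identity)}\label{lem:compl}
If $0<{\rm Im}\,\xi\le h_0$, then
\be\label{compl}
\sum_{k\in\Z^g}e_k\,\sW_k(\xi_k)=e_0\,,
\ee
with convergence in $\|\cdot\|_{3\rho}$. The same holds for real $\xi$ such that $\inf_k\langle k\rangle^{g+1}\dist(\xi_k,\ka\cdot\bS)>0$.
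\end{lemma}

\begin{proof}
Fix $\ph\in\T^g$ and $x\neq0$, and take $\ph_0=\ph-\ka x$. The function
$$
K(P):=e^{\ii\xi x}\phi(\ph;\xi)\phi(-\ph_0;\xi)=F(\ph_0;E)^2\,\big(\psi_P(0,x)/\psi_P(0,0)\big)^2
$$
is single valued and holomorphic on $\Gamma\setminus\{\infty\}$. At a branch point $P=P^*$, so Proposition \ref{prop:fg} gives
\be\label{Kedge}
K(E_i)=F(\ph;E_i)F(\ph_0;E_i)\,.
\ee
The differential $K\,dE/\mathsf R=K\,d\xi/(yN_1)$ has its finite poles at the branch points. The sum of their residues is
$$
2\sum_{i=0}^{2g}\frac{F(\ph;E_i)F(\ph_0;E_i)}{\mathsf R'(E_i)}=2\,,
$$
because the numerator is a monic polynomial of degree $2g$. At infinity, by \eqref{expansion}, the differential equals $e^{\ii\xi x}(2/\xi+O(\xi^{-2}))d\xi$.

The function ${\rm Im}\,\xi$ is single valued on $\Gamma$, since the periods of $d\xi$ are real. For $0<\delta\le h_0$ we integrate over the
level set ${\rm Im}\,\xi=\delta$, which is parametrized by ${\rm Re}\,\xi\in\R$. If $x>0$, we apply the residue theorem and Jordan's lemma
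in the region ${\rm Im}\,\xi>\delta$ of $\Gamma$ and obtain $0$. If $x<0$, we use the region ${\rm Im}\,\xi<\delta$ and obtain $-4\pi\ii$.
These are also the values of $\int 2e^{\ii\xi x}d\xi/\xi$. Expanding $\phi(\ka x-\ph;\xi)$ in Fourier series and shifting $\xi$ in each term, we get
$$
\int_{\R+\ii\delta}e^{\ii\xi x}\Big[\sum_ke_k\Big(\frac{\phi_{-k}\,\phi(\ph;\cdot)}{yN_1}\Big)(\xi_k)-\frac2\xi\Big]d\xi=0\qquad\forall\,x\ne0\,.
$$
By \eqref{expansion}, the terms with $k\neq0$ are summable in $L^1(\R+\ii\delta)$, and the term $k=0$ differs from $2/\xi$ by an integrable function.
So the bracket vanishes almost everywhere, and hence everywhere, being continuous from the right.
Applying $\frac12(\xi-\ii\pa)$ gives \eqref{compl}. For real $\xi$ we let $\delta\to0$, using \eqref{Wk} and dominated convergence.
\end{proof}

\subsection{Frequencies of KdV}

\begin{lemma}\label{lem:freq}
(i) There are $C,c>0$ such that $|\{\xi\in\R:|\eta-\Omega(\xi)|\le t\}|\le Ct^c$ for all $p\in\Xi$, $\eta\in\R$ and $t\le1$.\\
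(ii) For almost every $p\in\Xi$ one has $\om\cdot\ell\ne\Omega(\ka\cdot\ell)$ for all $\ell\in\Z^g\setminus\bS$.
\end{lemma}

\begin{proof}
(i) We have $\Omega'(\xi)=N_3(E)/N_1(E)$. For $s\le1$, the condition $|N_3|\le s|N_1|$ defines a bounded number of intervals in a bounded range of $E$,
of total length at most $Cs^{1/(g+1)}$. There $\xi$ is H\"older continuous in $E$ with exponent $1/2$.
The remaining $\xi$ form a bounded number of intervals on which $|\Omega'|\ge s$. Take $s=t^{1/2}$.

(ii) The difference $\om\cdot\ell-\Omega(\ka\cdot\ell)$ is invariant under a common translation of the $E_i$,
so we may drop the condition on the average of $q$. The hyperplanes $\ka\cdot\ell\in\ka\cdot\bS$ divide the space of all $(E_0,\ka,h)$ into
finitely many connected open sets. On each of them the difference is a real analytic function of the $E_i$.
In such a set, fix $E_0=0$ and a vector $\ka$ with algebraically independent components, and let $h\to0$.
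The gaps shrink together with the zeros of $N_1$ and $N_3$ that they contain. Therefore $\Omega(\xi)\to\xi^3$ and $\om_j\to\ka_j^3$, and the difference tends to
$\sum\ell_j\ka_j^3-(\sum\ell_j\ka_j)^3$. For $\ell\notin\bS$ this is a nonzero polynomial in $\ka$ with integer coefficients, so the limit is not zero.
\end{proof}

\subsection{The unperturbed linearized operator}

\begin{proposition}\label{prop:LD0}
For $p\in\Xi\cap\DC(\gamma)$ and all large $M$, the pair $(p,\tc^0(p))$ satisfies $\LD_M$.
\end{proposition}

\begin{proof}
If $|\eta|\ge M^{13g}$, apply Lemma \ref{lem:high} with $m=M$. Otherwise, by \eqref{near}, we may assume $|\theta|\le M^{13g}$.
Let $t:=e^{-M^{1/3}}$. By Lemma \ref{lem:freq}-(i), outside a set of $\xi$ of measure $CM^gt^c\le e^{-M^\sigma}$ we have
$$
\dist(\xi_k,\ka\cdot\bS)\ge t\langle k\rangle^{-g-1}\quad\forall\,k\,,\qquad |\eta_k-\Omega(\xi_k)|\ge t\quad\forall\,|k|\le M\,.
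$$
For such $\xi$ let
$$
v:=\sum_{|k|\le M}\frac{e_k\sW_k(\xi_k)}{\eta_k-\Omega(\xi_k)}\,,\qquad w:=\Pi_Mv\,.
$$
By \eqref{Wk}, $\|v\|_{3\rho}\le Ct^{-2}\le e^{\sqrt M}$. By \eqref{cov}, \eqref{Wk} and \eqref{compl},
$\|\cL^0(\theta)v-e_0\|_{2\rho}\le Ct^{-1}e^{-\rho M}$. Finally $\|\cL^0(\theta)\Pi_M^\perp v\|_{2\rho}\le M^Ct^{-2}e^{-\rho M/2}$.
So $\theta$ is $M$-regular.
\end{proof}

At $\theta=0$ the Floquet solutions degenerate, and we use parity and the non-degeneracy of the frequencies.

\begin{proposition}\label{prop:centre}
For almost every $p\in\Xi$ and every $n\ne0$ there is an even trigonometric polynomial $\bar w_n$ with real coefficients such that
\be\label{centre}
\|\cL^0(0)\bar w_n-(e_n-e_{-n})\|_{2\rho}\le1/8\,.
\ee
\end{proposition}

\begin{proof}
We may assume that $p\in\DC(\gamma')$ for some $\gamma'>0$ and that Lemma \ref{lem:freq}-(ii) applies.
We use \eqref{compl} at $\xi=\pm\ka\cdot n+\ii\delta$, multiply by $e_{\pm n}$ and subtract. This gives
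$$
e_n-e_{-n}=\sum_{\ell}v_\ell(\delta)\,,\qquad
v_\ell(\delta):=e_\ell\,\Big(\frac{\phi_{n-\ell}-\phi_{-n-\ell}}{2yN_1}\,(\xi-\ii\pa)\phi\Big)\Big|_{\xi=\ka\cdot\ell+\ii\delta}\,.
$$
Let $\delta\to0$. By \eqref{Wk} and the diophantine condition, the sum over $\ell\notin\bS$ converges in $\|\cdot\|_{3\rho}$, uniformly in $\delta$.
For these $\ell$ we have $\cL^0(0)v_\ell(0)=(\om\cdot\ell-\Omega(\ka\cdot\ell))v_\ell(0)$, so $v_\ell(0)$ lies in the range of $\cL^0(0)$.

If $\ell\in\bS$, then $\xi=\ka\cdot\ell$ corresponds to a branch point $E_i$. Since the line $\ka\R$ is dense in $\T^g$, \eqref{Kedge} yields
$e^{\ii\ell\cdot(\ph-\ph_0)}\phi(\ph)\phi(-\ph_0)=F(\ph;E_i)F(\ph_0;E_i)$ for all $\ph,\ph_0$.
So $e_\ell\phi$ is a multiple of the even function $F(\cdot\,;E_i)$, and $\phi_{n-\ell}-\phi_{-n-\ell}$ vanishes at $\delta=0$.
This cancels the simple zero of $y$. Hence $v_\ell(\delta)$ converges to a multiple of $\pa F(\cdot\,;E_i)$,
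which is a combination of the $\pa_{\ph_j}q$. These also lie in the range. Indeed, differentiating $\Dom q+\pa^3q-6q\pa q=0$ with respect to the parameter $\om_j$ gives
$$
\ii\cL^0(0)\frac{\pa q}{\pa\om_j}=-\pa_{\ph_j}q\,.
$$
Thus $e_n-e_{-n}$ is a limit in $\|\cdot\|_{2\rho}$ of functions $\cL^0(0)v$ with $\|v\|_{3\rho}<\infty$.
It remains to truncate $v$, and to take its even part and the real parts of its coefficients.
\end{proof}

\section{Nash-Moser theorem}

We look for $U_\e$ together with a change of variable of $\T^g$. Given an even function $V$ and a small odd function $\beta$,
define $U$ by
\be\label{change}
U(\ph+\ka\beta(\ph))=V(\ph)\,.
\ee
In the new variable, $\ka\cdot\pa_\ph$ and $\Dom$ become the commuting vector fields
$$
D_x:=J^{-1}\pa\,,\qquad D_t:=\Dom-(\Dom\beta)D_x\,,\qquad J:=1+\pa\beta\,.
$$
Below, the derivatives of $f$ are evaluated at $(V,D_xV)$. We set
$$
a:=1+\e f_{u_xu_x}\,,\qquad b:=6V+\e f_{uu}-\e D_xf_{uu_x}\,.
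$$
The unknown is $z=(V,\beta,\mu)$, where $\mu$ is a constant, and we want to solve
\be\label{FG}
\begin{aligned}
\cF(z)&:=D_tV-D_x\big(-D_x^2V+3V^2+\e f_u-\e D_xf_{u_x}\big)=0\,,\\
\cG(z)&:=a^{-1/3}J-\mu=0\,.
\end{aligned}
\ee
The first equation says that $U(\ka x+\om t+\ph_0)$ solves \eqref{pde}.
The second one will make the highest order coefficient of the linearized operator constant.
By \eqref{rev}, $\cF$ is odd, while $\cG,a,b,J$ are even. To $z$ we attach the coefficient
\be\label{cz}
\tc(z)=(m_3,a_1)\,,\qquad m_3:=\mu^{-3}\,,\quad a_1:=J^{-1}\big(b+\Dom\beta-\pa(aJ^{-1}\pa J^{-1})\big)\,.
\ee
Let $z^0:=(q,0,1)$ and $|z|_r:=|\mu|+\sum\langle\ell\rangle^4e^{r|\ell|}(|V_\ell|+|\beta_\ell|)$.
Expanding $f$ in Taylor series at $(q,\pa q)$ and using that $\|\cdot\|_r$ is an algebra norm, one finds $\delta_0>0$ with the following property.
The maps $\cF,\cG,\tc$ are holomorphic and bounded on the ball $|z-z^0|_r\le2\delta_0$, with values in the spaces normed by $\|\cdot\|_r$.
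This holds uniformly for $r\le2\rho$, small $\e$, and $p$ in a complex neighbourhood of $\Xi$. Moreover
\be\label{start}
\|\cF(z^0)\|_{2\rho}+\|\cG(z^0)\|_{2\rho}+\|\tc(z^0)-\tc^0\|_{2\rho}\le C|\e|\,.
\ee

\begin{theorem}{\bf (Nash-Moser)}\label{thm:NM}
For every $\delta>0$ there are $\gamma,\e_0,C_*>0$ and scales $M_0<M_\sharp$ such that, for $|\e|\le\e_0$, one has $\e_*:=C_*|\e|\le1$ and the following holds.
There are decreasing measurable sets $\Xi_M\subset\Xi\cap\DC(\gamma)$, indexed by the scales $M\ge M_0$, with $|\Xi\setminus\bigcap_M\Xi_M|\le\delta$.
If $\cQ_M$ denotes the family of the $M$-cubes which meet $\Xi_M$, then:
\begin{description}
\item $({\bf S1})_M$ If $M\ge M_\sharp$, for each $Q\in\cQ_M$ there is a holomorphic map $p\mapsto z_M(p)$ on $\widehat Q$, real valued for real $p$, with
\be\label{err}
\|\cF(z_M)\|_{\rho_{M/2}}+\|\cG(z_M)\|_{\rho_{M/2}}\le\e_*e^{-M^{0.9}}\,.
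\ee
One has $z_{M_\sharp}=z^0$. For $M>M_\sharp$, with $z_{M/2}$ taken from the cube of $\cQ_{M/2}$ which contains $Q$,
\be\label{incr}
|z_M-z_{M/2}|_{\rho_{M/2}}+\|\tc(z_M)-\tc(z_{M/2})\|_{\rho_{M/2}}\le\e_*e^{-M^{0.8}}\,.
\ee
\item $({\bf S2})_M$ Let $\tc_M:=\tc^0$ for $M<M_\sharp$ and $\tc_M:=\tc(z_M)$ for $M\ge M_\sharp$.
For every $p\in\Xi_M$ the pair $(p,\tc_M(p))$ satisfies $\LD_M$.
\end{description}
\end{theorem}

Theorem \ref{thm:NM} is proved in Section \ref{sec:proof}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Xi_\e:=\bigcap_M\Xi_M$. For $p\in\Xi_\e$, by \eqref{incr} and \eqref{err}, $z_M(p)$ converges in $|\cdot|_\rho$ to a real solution
$z=(V,\beta,\mu)$ of \eqref{FG} with $|z-z^0|_\rho\le C|\e|$. For small $\e$ the map $\ph\mapsto\ph+\ka\beta(\ph)$ is an odd analytic diffeomorphism of $\T^g$,
whose inverse is $O(\e)$-close to the identity for $|{\rm Im}\,\ph_j|\le\rho/2$. The function $U_\e:=U$ defined by \eqref{change} has all the stated properties.
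\end{proof}

\section{Reduction of the linearized operator and the Newton step}\label{sec:red}

\begin{lemma}{\bf (Reduction)}\label{lem:red}
Given $\hat z=(\hat V,\hat\beta,\hat\mu)$, define $h:=\hat V-\hat\beta D_xV$ and $k:=Jh$. Then, with $\cL=\cL(\,\cdot\,;p,\tc(z))$,
\begin{align}
J\,d\cF(z)[\hat z]&=\ii\cL(0)k+\pa^2\big(((\mu+\cG)^{-3}-\mu^{-3})\pa k\big)+\hat\beta\,\pa\cF\,,\label{dF}\\
d\cG(z)[\hat z]&=J\,d_V(a^{-1/3})[h]+\pa(a^{-1/3}\hat\beta)-\hat\mu\,.\label{dG}
\end{align}
\end{lemma}

\begin{proof}
The variations of $D_x$ and $D_t$ in the direction $\hat\beta$ are $-(D_x\hat\beta)D_x=[\hat\beta D_x,D_x]$ and
$-(D_t\hat\beta)D_x=[\hat\beta D_x,D_t]$. Consequently every expression $\mathcal E$ built from $V$ by means of $D_x$, $D_t$ and composition with functions satisfies
$$
d\mathcal E[\hat z]=d_V\mathcal E[h]+\hat\beta D_x\mathcal E\,.
$$
Taking $\mathcal E=a^{-1/3}$ and using $dJ=\pa\hat\beta$ gives \eqref{dG}. For $\mathcal E=\cF$ we have
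$d_V\cF[h]=D_th+D_x(D_x(aD_xh)-bh)$. Now $JD_x=\pa$, and
\begin{align*}
JD_t(k/J)&=\Dom k-\pa\big(J^{-1}(\Dom\beta)k\big)\,,\\
D_x\big(aD_x(k/J)\big)&=\pa(aJ^{-3}\pa k)+J^{-1}\pa(aJ^{-1}\pa J^{-1})\,k\,.
\end{align*}
Hence $J\,d_V\cF[h]=\Dom k+\pa^2(aJ^{-3}\pa k)-\pa(a_1k)$. Since $aJ^{-3}=(\mu+\cG)^{-3}$, \eqref{dF} follows from \eqref{cov}.
\end{proof}

\begin{lemma}{\bf (Newton step)}\label{lem:newton}
Let $r:=\rho_{M/4}$ and $\e_*\le1$, and let $p$ satisfy \eqref{dio}. Assume that $|z-z^0|_r\le\delta_0$ and
$$
\|\cF(z)\|_r+\|\cG(z)\|_r\le\mathsf e:=\e_*e^{-(M/2)^{0.9}}\,.
$$
Let $\overline W$ be a matrix with real entries which maps odd functions $v=\Pi_Mv$ to even trigonometric polynomials, and such that
\be\label{Wbar}
\|\overline Wv\|_r\le e^{m(M)}\|v\|_r\,,\qquad \|\cL(0;p,\tc(z))\overline Wv-v\|_r\le\tfrac12\|v\|_r\,.
\ee
Then there is $\hat z$ such that $z_{M/2}:=z$ and $z_M:=z+\hat z$ satisfy \eqref{err} and \eqref{incr}.
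For fixed $\overline W$, $\hat z$ is holomorphic in $(p,z)$, and it is real valued if $(p,z)$ is.
\end{lemma}

\begin{proof}
We insert a bounded number of equally spaced exponents between $r$ and $\rho_{M/2}$.
In passing from one of them to the next, a derivative costs a factor $(\log M)^C$ and $\Pi_M^\perp$ gains a factor $e^{-M^{0.95}}$.

By \eqref{Wbar}, $T:=\Pi_M\cL(0)\overline W$ is invertible on the odd functions $v=\Pi_Mv$, and its inverse has norm at most $2$. We define
\begin{gather*}
k:=\ii\,\overline WT^{-1}\Pi_M(J\cF)\,,\qquad h:=k/J\,,\qquad \mathcal T:=\cG+J\,d_V(a^{-1/3})[h]\,,\\
\hat\mu:=\mathcal T_0\,,\qquad \hat\beta:=-a^{1/3}\pa^{-1}\Pi_M(\mathcal T-\mathcal T_0)\,,\qquad \hat V:=h+\hat\beta D_xV\,,
\end{gather*}
where $\mathcal T_0$ is the average of $\mathcal T$. Then $\hat V$ is even, $\hat\beta$ is odd, and the last assertion of the lemma is clear.
By \eqref{dio} and \eqref{Wbar}, $|\hat z|_{\rho_{M/2}}\le M^Ce^{m(M)}\mathsf e$. Since $m(M)\le2(\log_2M)^\tb$, this gives \eqref{incr}.

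By construction $J\cF+\ii\cL(0)k=\Pi_M^\perp v$ with $\|v\|_r\le C\mathsf e$, and by \eqref{dG} $\cG+d\cG[\hat z]=\Pi_M^\perp\mathcal T$.
The last two terms in \eqref{dF} are bilinear in $(\cF,\cG)$ and $\hat z$. By Taylor's formula the left hand side of \eqref{err} is at most
$$
M^Ce^{2m(M)}\big(\mathsf e^2+\mathsf e\,e^{-M^{0.95}}\big)\le\e_*e^{-M^{0.9}}\,,
$$
because $\mathsf e^2\le\e_*\exp(-2^{0.1}M^{0.9})$.
\end{proof}

\section{Multiscale analysis}\label{sec:ms}

In this section $M$ is a large scale, $m:=m(M)$, and $Y_i$ is defined in \eqref{consts}. Note that
\be\label{scales}
m^\sigma\ge(\log_2M)^2\,.
\ee
Hence $e^{-cm^\sigma}$ is smaller than any negative power of $M$, whereas $m$ and $1/r_m$ are smaller than any positive power of $M$.

\subsection{Elimination of multiple resonances}

\begin{proposition}\label{prop:elim}
If $A=A(g)$ is large enough, the following holds. Let $Q$ be an $m$-cube which meets $\Xi\cap\DC(\gamma)$.
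Let $p\mapsto\tc(p)$ be holomorphic and $m$-admissible on $\widehat Q$, and real for real $p$.
Then there is a measurable set $\mathcal E_Q\subset Q$ with $|\mathcal E_Q|\le Y_0^{-2}$ such that, if $p\in Q\setminus\mathcal E_Q$
and $(p,\tc(p))$ satisfies $\LD_m$, there is a set $\cB(p)\subset\R^2$ with these properties.
\begin{description}
\item (B1) If $|\theta|\le M^2$ and $\theta\notin\cB(p)$, there is $w=\Pi_{2m}w$ with real coefficients such that
$$
\|w\|_{\rho_{2m}}\le e^{2\sqrt m}\,,\qquad \|\cL(\theta;p,\tc(p))w-e_0\|_{\rho_{2m}}\le1/8\,.
$$
\item (B2) $p\cdot\ell\notin\cB(p)$ for $Y_8<|\ell|\le M$.
\item (B3) If $\theta\in\cB(p)$ and $|\theta|\le Y_0$, there is $i\in\{2,5,8\}$ such that $\theta+p\cdot\ell\notin\cB(p)$ for all $Y_i<|\ell|\le Y_{i+1}$.
\end{description}
\end{proposition}

\begin{proof}
The exponents $C$ in this proof depend only on $g$, and not on $A$. We put $t:=e^{-m^\sigma/3}$.
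\\[1mm]
{\sc Step 1: a semi-algebraic resonant set.}
Let $\tilde\tc(p)$ be obtained from $\tc(p)$ by keeping the Fourier modes $|\ell|\le m$ and taking the Taylor polynomial of degree $m$ at the centre of $Q$.
By Cauchy's estimates, $\|\tilde\tc-\tc\|_{\rho_{2m}}\le e^{-m^{0.8}}$ on $Q$. With $\|w\|_*^2:=\sum|w_\ell|^2e^{2\rho_{2m}|\ell|}$, define
$$
\mathsf s(p,\theta):=\min\Big\{\|\cL(\theta;p,\tilde\tc(p))w-e_0\|_*^2+e^{-4\sqrt m}\|w\|_*^2\ :\ w=\Pi_{2m}w\,,\ w_\ell\in\R\Big\}\,,
$$
$$
\cB:=\big\{(p,\theta):\ p\in Q\,,\ |\theta|\le M^2\,,\ \mathsf s(p,\theta)>5e^{-2\sqrt m}\big\}\,.
$$
The function to be minimized is a positive definite quadratic polynomial in $O(m^g)$ variables.
By Cramer's rule, $\cB$ has complexity $m^C$. If $\theta\notin\cB(p)$ and $|\theta|\le M^2$, the minimizer satisfies (B1),
by the Cauchy-Schwarz inequality and \eqref{pert}.

Suppose that $\theta+p\cdot n$ is $m$-regular for all $|n|\le m$. Lemma \ref{lem:glue} with $L=m$, $r=\rho_m$, $r'=\rho_{2m}$ applies with $\|R\|_r\le1/4$.
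It gives $w=\Pi_{2m}w$ with $\|w\|_{\rho_{2m}}\le2e^{\sqrt m}$ and an error at most $e^{-cm/(\log m)^2}$.
By \eqref{pert}, $\mathsf s(p,\theta)\le5e^{-2\sqrt m}$. Therefore
\be\label{Bsing}
\theta\in\cB(p)\quad\Longrightarrow\quad\theta+p\cdot n\ \text{ is $m$-singular for some }|n|\le m\,.
\ee
If $\LD_m$ holds at $p$, then $|\cB(p)|\le M^3e^{-m^\sigma}$, so $\cB(p)$ contains no disc of radius $t$.
We delete from $\cB$ all the fibres which contain such a disc. The complexity is still $m^C$.
Now every point of $\cB(p)$ lies within $t$ of the boundary of $\cB(p)$. By (SA3), the $s$-neighbourhood $\cB(p)^s$ satisfies
\be\label{thin}
|\cB(p)^s|\le M^Cs\,,\qquad t\le s\le1\,,\quad p\in Q\,.
\ee

Let $\zeta(\eta;p):=\zeta(\eta;p,\tc(p))$ be given by Lemma \ref{lem:high}, with both of its scales equal to $m$.
Let $Y\ge Y_1$, $|\theta|\le Y_0$, $|p\cdot\ell|>2Y$ and $\theta+p\cdot\ell\in\cB(p)$.
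By \eqref{Bsing}, \eqref{near} and Lemma \ref{lem:high} there is $\ell'$ such that
\be\label{far}
|\ell'-\ell|\le m\,,\qquad |\om\cdot\ell'|\ge Y\,,\qquad |\xi+\ka\cdot\ell'-\zeta(\eta+\om\cdot\ell';p)|\le t\,.
\ee
{\sc Step 2: two resonances almost determine $\theta$.}
Consider the set
\begin{multline*}
\mathcal T(p):=\{0\}\cup\big\{\theta\in\cB(p):\ |\theta|\le Y_0\ \text{ and }\ \theta+p\cdot\ell_1,\ \theta+p\cdot\ell_2\in\cB(p)\\
\text{for some }\ Y_2<|\ell_1|\le Y_3\,,\ \ Y_5<|\ell_2|\le Y_6\big\}\,.
\end{multline*}
We claim that, for $p$ outside a set of measure $Y_0^{-3}$, both coordinate projections of $\mathcal T(p)$ have measure at most $\lambda:=t^{1/3}$.

For $Y\in\{Y_1,Y_4\}$ let $Z(p)$ be the set of $z\in\R^2$, $|z|\le2Y$, such that one of the coordinate projections of
$\cB(p)\cap(\cB(p)-z)$ contains an interval of length $t^{1/2}$. For such $z$ the set $\cB(p)^t\cap(\cB(p)^t-z)$ has area at least $t^{3/2}$.
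Integrating in $z$ and using \eqref{thin}, we get
$$
t^{3/2}|Z(p)|\le|\cB(p)^t|^2\le M^Ct^2\,.
$$
The set $Z$ has complexity $m^C$. By Lemma \ref{lem:steep}, we have $p\cdot\ell\notin Z(p)$ for all $Y^A<|\ell|\le M$,
except for a set of $p$ of measure $m^C(Y^{1-A}+M^Ct^{1/6})\le\frac12Y_0^{-3}$.

Take $p$ outside these two sets and fix $\ell_1,\ell_2$. If $|p\cdot\ell_1|\le2Y_1$ or $|p\cdot\ell_2|\le2Y_4$, the corresponding points $\theta$
have projections of measure at most $m^Ct^{1/2}$, by (SA1) and the definition of $Z$.
Otherwise \eqref{far} holds for some $\ell_1'$ with $Y=Y_1$ and for some $\ell_2'$ with $Y=Y_4$. Subtracting,
$$
\big|\zeta(\eta+\om\cdot\ell_1';p)-\zeta(\eta+\om\cdot\ell_2';p)-\ka\cdot(\ell_1'-\ell_2')\big|\le2t\,.
$$
Here $|\om\cdot\ell_1'|\le CY_3$ and $|\om\cdot\ell'_2|\ge Y_4$. By \eqref{zeta}, the derivative in $\eta$ of the expression inside the modulus is
at least $cY_3^{-2/3}$ in absolute value, for $|\eta|\le Y_0$. So $\eta$ lies in an interval of length $Mt$.
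By \eqref{far}, $\xi$ lies in an interval of length $2Mt$. Summing over $\ell_1,\ell_2,\ell_1',\ell_2'$ proves the claim.

The set $\mathcal T$ has complexity $Y_6^C$. We apply (SA2) to its two coordinate projections, and pair the resulting functions.
We obtain at most $Y_6^C$ maps
$$
\theta^\alpha=(\xi^\alpha,\eta^\alpha):Q\to[-Y_0,Y_0]^2\,,
$$
of complexity $Y_6^C$, such that for every $p$ as in the claim each point of $\mathcal T(p)$ lies within $\lambda$ of some $\theta^\alpha(p)$.
\\[1mm]
{\sc Step 3: there is no third resonance.}
We show that, after removing a further set of $p$ of measure $2Y_0^{-3}$,
\be\label{third}
\theta+p\cdot\ell\notin\cB(p)\qquad\forall\,\theta\in\mathcal T(p)\,,\quad Y_8<|\ell|\le M\,.
\ee
This implies (B2) and (B3), and completes the proof. Suppose that \eqref{third} fails for $\theta$ and $\ell$, and let $|\theta-\theta^\alpha(p)|\le\lambda$.

{\em Case $|p\cdot\ell|\le2Y_7$.} Then $p\cdot\ell$ belongs to
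$$
Z_\alpha(p):=\big\{|z|\le2Y_7:\ \dist(\theta^\alpha(p)+z,\cB(p))\le\lambda\big\}\,.
$$
This set has complexity $Y_6^C$ and, by \eqref{thin}, its fibres have area at most $M^C\lambda$.
By Lemma \ref{lem:steep}, summed over $\alpha$, the parameters concerned have measure at most
$Y_6^C(Y_7/Y_8+M^C\lambda^{1/3})\le Y_0^{-3}$, if $A$ is large.

{\em Case $|p\cdot\ell|>2Y_7$.} By \eqref{far} and \eqref{zeta} there is $\ell'$ with $Y_8/2\le|\ell'|\le2M$, $|\om\cdot\ell'|\ge Y_7$ and
\be\label{gal}
|G(p)|\le3\lambda\,,\qquad G(p):=\xi^\alpha(p)+\ka\cdot\ell'-\zeta(\eta^\alpha(p)+\om\cdot\ell';p)\,.
\ee
We first remove the $p$ at which $|\pa_{\ka_j}\theta^\alpha|>Y_7$ for some $\alpha$ and $j$.
By (SA2) the variation of $\theta^\alpha$ on each coordinate line is at most $Y_6^CY_0$, so these $p$ have measure at most $Y_6^C/Y_7\le\frac12Y_0^{-3}$.
Fix $\alpha$ and $\ell'$, choose $j$ with $|\ell'_j|\ge|\ell'|/g$, and let only $\ka_j$ vary. Then $\om\cdot\ell'$ is constant.
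Up to finitely many points, the set where $|\pa_{\ka_j}\theta^\alpha|\le Y_7$ consists of at most $Y_6^C$ intervals on which $\theta^\alpha$ is $C^1$.
By \eqref{zeta} and Cauchy's estimate on $\widehat Q$, on these intervals
$$
|\pa_{\ka_j}G-\ell'_j|\le CY_7+C|\ell'|^{1/3}/r_m\le|\ell_j'|/2\,.
$$
So \eqref{gal} holds on a set of measure at most $Y_6^C\lambda$. The sum over $\alpha$ and $\ell'$ is at most $M^C\lambda\le\frac12Y_0^{-3}$.
\end{proof}

From now on $A$ is fixed so that Proposition \ref{prop:elim} holds and $A\ge2g+10$.

\subsection{Large deviation estimates}

Let $m'$ be the smallest scale with $m'^\sigma\ge2m$. Then $m<m'\le(\log M)^C$.

\begin{proposition}\label{prop:LD}
Let $p\in\Xi\cap\DC(\gamma)$. For $k\in\{m,m',M\}$ let $\tc_k$ be real and $k$-admissible, with
\be\label{drift}
\|\tc_M-\tc_k\|_{\rho_{M/2}}\le e^{-k^{0.8}}\,.
\ee
Assume that $(p,\tc_{m'})$ satisfies $\LD_{m'}$, and that there is a set $\cB(p)$ satisfying (B3), and (B1) with the coefficient $\tc_m$.
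Then $(p,\tc_M)$ satisfies $\LD_M$.
\end{proposition}

\begin{proof}
Write $\cL(\theta):=\cL(\theta;p,\tc_M)$ and $r:=\rho_{M/2}$, and fix $\eta$.
If $|\eta|\ge Y_0$, we apply Lemma \ref{lem:high} with a box of size $\lfloor Y_0^{1/(13g)}\rfloor$. By the choice of $\sigma$, it gives the required bound.
So let $|\eta|\le Y_0$. By \eqref{near} the $M$-singular points satisfy $|\xi|\le Y_0$.
Put $\varrho:=e^{-m}$ and cover $[-Y_0,Y_0]$ by $O(Y_0/\varrho)$ intervals of length $\varrho/10$.
Let $I$ be one of them, and suppose that it contains a point $\xi'$ such that $\theta':=(\xi',\eta)$ is $M$-singular.
\\[1mm]
{\sc Choice of the columns.}
By (B1), \eqref{drift} and \eqref{pert}, we have $\theta'\in\cB(p)$. Let $i$ be given by (B3), and set
$$
\Lambda_1:=\{|n|\le Y_i\}\,,\qquad \Lambda_2:=\{Y_i<|n|\le Y_{i+1}\}\,.
$$
For $n\in\Lambda_2$ let $w^{(n)}$ be given by (B1) at $\theta'+p\cdot n$.
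Since $|\Lambda_1|e^{-m'^\sigma}<\varrho/10$, by $\LD_{m'}$ there is $\xi''\in I$ such that all the points $(\xi'',\eta)+p\cdot n$, $n\in\Lambda_1$,
are $m'$-regular for $\tc_{m'}$. For $n\in\Lambda_1$ let $w^{(n)}$ be the corresponding function of Definition \ref{def:reg}.

With these functions, which do not depend on $\xi$, and with $L=Y_{i+1}$, form the matrices $W$, $R(\xi)$, $T(\xi)$ of Lemma \ref{lem:glue} for the operator $\cL(\xi,\eta)$.
They are polynomials in $\xi$, and $\|W\|_r\le e^{m'}$. By \eqref{pert}, \eqref{scales} and \eqref{drift}, on the complex disc $|\xi-\xi'|\le\varrho$:
\begin{itemize}
\item the columns of $R(\xi)$ with index in $\Lambda_2$ form a matrix of norm $\|\cdot\|_r$ at most $1/2$;
\item $\|R(\xi)\|_r\le e^{m'}$, and $\|R(\xi'')\|_r\le1/2$.
\end{itemize}
{\sc Cartan's estimate.}
Write $T$ in blocks according to $\Lambda_1$ and $\Lambda_2$. Then $\|T_{22}^{-1}\|_r\le2$ on the disc, so the Schur complement
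$$
S(\xi):=T_{11}-T_{12}T_{22}^{-1}T_{21}
$$
is holomorphic there, with $\|S\|_r\le Ce^{m'}$. As $S^{-1}$ is a block of $T^{-1}$, we have $\|S(\xi'')^{-1}\|_r\le2$.
Hence $\det S$ satisfies the assumptions of Lemma \ref{lem:cartan} with $H=Cm'Y_i^g$.
We apply it with $t=M^{2\sigma}\le Y_0$. Outside a subset of $I$ of measure $C\varrho\,e^{-cM^{2\sigma}}$ we obtain $|\det S(\xi)|\ge\exp(-Y_i^{g+2})$.
For these $\xi$, Cramer's rule and the block inversion formula give
$$
\|T(\xi)^{-1}\|_r\le C(1+\|R\|_r)^2(1+\|S^{-1}\|_r)\le\exp(Y_i^{g+3})\,.
$$
Lemma \ref{lem:glue} now yields a function $w$, supported in $|\ell|\le Y_9+m'\le M$, with
$$
\|w\|_{\rho_M}\le\exp(Y_i^{g+4})\le e^{\sqrt M}\,,\qquad
\|\cL(\xi,\eta)w-e_0\|_{\rho_M}\le\exp\big(Y_i^{g+4}-\rho Y_i^A(\log_2M)^{-2}\big)\le1/4\,.
$$
So $(\xi,\eta)$ is $M$-regular. Summing over $I$, the singular $\xi$ have measure at most $CY_0e^{-cM^{2\sigma}}\le e^{-M^\sigma}$.
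\end{proof}

\section{Proof of Theorem \ref{thm:NM}}\label{sec:proof}

\subsection{The Nash-Moser iteration}

{\sc Choice of the constants.} Given $\delta>0$, we make the following choices, in this order.
\begin{enumerate}
\item We take $\gamma$ with $|\Xi\setminus\DC(\gamma)|\le\delta/3$. Then we take a scale $M_0$ beyond which all the preceding statements hold.
\item We take a scale $M_*$ with $m(M_*)\ge M_0$ and $\sum_{M>M_*}Y_0(M)^{-1}\le\delta/3$, the sum being over scales.
\item Let $\Xi^K$ be the closed set of the $p\in\Xi$ for which \eqref{centre} can be satisfied, for all $0<|n|\le M_*$, with
$\bar w_n=\Pi_K\bar w_n$ and $\|\bar w_n\|_{2\rho}\le K$. By Proposition \ref{prop:centre} we can take $K$ with $|\Xi\setminus\Xi^K|\le\delta/3$.
\item We take a scale $M_\sharp>M_*$ which is large in terms of $K$.
\item By \eqref{start}, we can take $C_*$ so that \eqref{err} holds at $M=M_\sharp$ with $z_{M_\sharp}=z^0$, and
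$\|\tc(z^0)-\tc^0\|_{2\rho}\le\e_*e^{-M_\sharp^{0.8}}$. Finally we take $\e_0\le1/C_*$ small.
\end{enumerate}
For $M_0\le M\le M_*$ we put $\Xi_M:=\Xi^K\cap\DC(\gamma)$. At these scales $({\bf S1})_M$ is void and $({\bf S2})_M$ is Proposition \ref{prop:LD0}.

Let now $M>M_*$, and assume that the construction has been carried out at all the smaller scales.
Summing \eqref{incr}, we see that whenever the coefficients are defined, each $\tc_k$ is $k$-admissible and
\be\label{drift2}
\|\tc_{k'}-\tc_k\|_{\rho_{k'/2}}\le e^{-k^{0.8}}\quad(k\le k')\,,\qquad \|\tc_k-\tc^0\|_{\rho_{k/2}}\le2e^{-M_\sharp^{0.8}}\,.
\ee
Likewise $|z_k-z^0|_{\rho_{k/2}}\le\delta_0$.
\\[1mm]
{\sc Definition of $\Xi_M$.} Let $m=m(M)$. We apply Proposition \ref{prop:elim} to each $Q\in\cQ_m$, with the coefficient $\tc_m$, and put
\be\label{defXi}
\Xi_M:=\Xi_{M/2}\setminus\bigcup_{Q\in\cQ_m}\mathcal E_Q\,.
\ee
By $({\bf S2})_m$, for every $p\in\Xi_M$ there is a set $\cB(p)$ satisfying (B1)--(B3) at the scale $M$.
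\\[1mm]
{\sc Proof of $({\bf S1})_M$.} There is nothing to prove for $M\le M_\sharp$, so let $M>M_\sharp$.
Let $Q\in\cQ_M$, choose $p_0\in Q\cap\Xi_M$, and put $r:=\rho_{M/4}$ and $\cL:=\cL(\,\cdot\,;p_0,\tc_{M/2}(p_0))$.
For each pair $\pm n$ with $0<|n|\le M$ we construct an even function $\bar w_n=\Pi_{2M}\bar w_n$ with real coefficients such that
\be\label{cols}
\|\bar w_n\|_r\le e^{m}\|e_n-e_{-n}\|_r\,,\qquad \|\cL(0)\bar w_n-(e_n-e_{-n})\|_r\le\tfrac14\|e_n-e_{-n}\|_r\,.
\ee
For $|n|\le M_*$ we use the functions provided by $p_0\in\Xi^K$. They satisfy \eqref{cols} by \eqref{centre}, \eqref{pert}, \eqref{drift2}
and the choice of $M_\sharp$.

For $|n|>M_*$, let $M'$ be the scale with $M'/2<|n|\le M'$. Then $M_*<M'\le M$ and $p_0\in\Xi_{M'}$.
Properties (B2) and (B1) at the scale $M'$ provide a function $w$ for the point $\theta=p_0\cdot n$ and the coefficient $\tc_{m(M')}(p_0)$.
By \eqref{pert}, \eqref{scales} and \eqref{drift2} we have $\|\cL(p_0\cdot n)w-e_0\|_r\le1/4$. We set
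$$
\bar w_n(\ph):=(e_nw)(\ph)+(e_nw)(-\ph)\,.
$$
Then \eqref{cols} follows from \eqref{cov}, because $\cL(0)$ anticommutes with the reflection $\ph\mapsto-\ph$.

Define $\overline W$ by $\overline W(e_n-e_{-n}):=\bar w_n$. Since $\|\cdot\|_r$ is a weighted $\ell^1$ norm, \eqref{cols} gives \eqref{Wbar} at $p=p_0$,
with $1/4$ in place of $1/2$. For $p\in\widehat Q$, Cauchy's estimate on the polydisc of the previous scale gives
$$
|p-p_0|+\|\tc_{M/2}(p)-\tc_{M/2}(p_0)\|_r\le Cr_M/r_{M/2}\le C\,2^{-(\log_2M)^{\tb+1}}\,.
$$
This is much smaller than $M^{-3}e^{-m}$. By \eqref{pert}, the same matrix $\overline W$ satisfies \eqref{Wbar} for all $p\in\widehat Q$.
Lemma \ref{lem:newton}, applied to $z=z_{M/2}(p)$, now gives $z_M$ and proves $({\bf S1})_M$.
\\[1mm]
{\sc Proof of $({\bf S2})_M$.} For $M<M_\sharp$ this is Proposition \ref{prop:LD0}.
For $M\ge M_\sharp$ we apply Proposition \ref{prop:LD}. Its assumptions hold by \eqref{drift2}, $({\bf S2})_{m'}$ and \eqref{defXi}.
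This completes the induction.

\subsection{Measure estimates}

For $M>M_*$, the family $\cQ_{m(M)}$ contains at most $Cr_{m(M)}^{-2g}\le Y_0(M)$ cubes.
By \eqref{defXi} and Proposition \ref{prop:elim}, $|\Xi_{M/2}\setminus\Xi_M|\le Y_0(M)^{-1}$. Therefore
$$
\Big|\Xi\setminus\bigcap_M\Xi_M\Big|\le|\Xi\setminus\DC(\gamma)|+|\Xi\setminus\Xi^K|+\sum_{M>M_*}Y_0(M)^{-1}\le\delta\,.
$$
The proof of Theorem \ref{thm:NM}, and hence of Theorem \ref{main}, is complete. \qed

\end{document}
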